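# The Kneser–Tits problem for exceptional groups over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exceptional Tits indices for which the Kneser–Tits conjecture holds over every field. We prove it for ${}^2E_{6,1}^{35}$ and $E_{7,1}^{48}$, and we disprove it in every characteristic for $E_{7,1}^{66}$, $E_{8,1}^{91}$ and $E_{8,1}^{133}$. With earlier results, this settles all exceptional indices.

## 1. Introduction

Let $G$ be a simply connected, absolutely almost simple, isotropic group over a field $k$. Let $G(k)^+$ be the subgroup generated by the $k$-points of the unipotent radicals of the parabolic $k$-subgroups. The *Whitehead group* is $W(k,G)=G(k)/G(k)^+$. The Kneser–Tits conjecture predicts that it is trivial. The conjecture fails for certain classical groups, by Platonov [Pl] in type $A$ and by Monastyrnyi–Yanchevskii [MY] in type $D$.

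### Previous results

For exceptional groups over an arbitrary field, the following is known. See [Gi09] for a survey and [Če, §2] for a list as of November 2026.

* $W(k,G)=1$ if the $k$-rank is at least 2. After [Ti78], [PR] and [CP], two indices remained. Parimala, Tignol and Weiss [PTW] settled $E_{8,2}^{66}$. Alsaody–Chernousov–Pianzola [ACP] and Thakur [Th] settled $E_{8,2}^{78}$.
* In rank one, $W(k,G)=1$ for $F_{4,1}^{21}$ [Ti78, CP], for ${}^2E_{6,1}^{29}$ [Ga], and for $E_{7,1}^{78}$ [ACP, Th]. For the trialitarian indices ${}^{3,6}D_{4,1}^9$ see [Pr08] and [Gi09]. We include a short proof of that case for completeness.

By Tits' tables [Ti66], five indices remain:
$${}^2E_{6,1}^{35},\qquad E_{7,1}^{48},\qquad E_{7,1}^{66},\qquad E_{8,1}^{91},\qquad E_{8,1}^{133}.$$
The conjecture holds for all groups over global fields [Gi09] and over fields of separable dimension at most 2 [Če]. The main case in [Če] is $E_{7,1}^{66}$. Gille [Gi15] constructed non-rational exceptional groups, but I know of no earlier example of an exceptional group with $W(k,G)\ne1$.

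### New results

**Theorem A.** *If $G$ has index ${}^2E_{6,1}^{35}$ or $E_{7,1}^{48}$ over an arbitrary field $k$, then $W(k,G)=1$.*

**Theorem B.** *For each of the indices $E_{7,1}^{66}$, $E_{8,1}^{91}$, $E_{8,1}^{133}$ and each characteristic, there are a field $F$ of that characteristic and a simply connected $F$-group $G$ of that index with $W(F,G)\neq1$.*

For $E_{7,1}^{66}$ one can take $F=\mathbb Q_p((t_1))((t_2))((t_3))$. In type $E_8$, the theorem gives isotropic groups for which $G(F)$ is not simple as an abstract group.

The two theorems and the results listed above give a complete classification.

**Corollary C.** *The Kneser–Tits conjecture holds over all fields for an isotropic exceptional Tits index if and only if that index is not $E_{7,1}^{66}$, $E_{8,1}^{91}$ or $E_{8,1}^{133}$.*

### Methods and credit

The main tool is Theorem 3.1. Over a complete discretely valued field, it maps the Whitehead group onto the group of $R$-equivalence classes of the reductive quotient of any parahoric subgroup. The case of good reduction is in [Gi09, §7]. The method extends Platonov's, and the construction of exceptional forms by Bruhat–Tits theory follows Tits [Ti90]; compare also [Gi15]. Section 6.3 uses the spinor Whitehead group studied in [MY].

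Theorem A combines the Gille–Merkurjev norm principle with the results and the method of [PTW, §2].

For $E_{8,1}^{91}$ we use a 14-dimensional form $q$ such that $\mathrm{PGO}^+(q)$ is not $R$-trivial. In characteristic not 2, this form and this property are due to Archita and Becher [AB], following a method of Gille [Gi97b]. In that case our contribution is only the application to $E_8$ and a proof that also covers characteristic 2.

Reductive groups are connected. Simple roots are numbered as in Bourbaki.

## 2. $R$-equivalence

Let $k$ be an infinite field and let $\mathcal O$ be the semilocal ring of $k[u]$ at $u=0,1$. For a linear algebraic $k$-group $H$, put
$$RH(k)=\{h(1): h\in H(\mathcal O),\ h(0)=1\}.$$
This is a normal subgroup of $H(k)$, with quotient denoted $H(k)/R$. The quotient is trivial if $H$ is connected and rational as a variety.

**Lemma 2.1.**

(a) *If $1\to N\to H\to H'\to1$ is exact and $N$ is $k$-split solvable, then $H(k)/R\cong H'(k)/R$.*

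(b) *If $H$ is reductive and $P$ is a parabolic $k$-subgroup with Levi subgroup $L$, then $L(k)/R\to P(k)/R\to H(k)/R$ are isomorphisms.*

*Proof.* (a) Torsors under $N$ over $k$ and over $\mathcal O$ are trivial. So $H\to H'$ is surjective on $k$-points and on $\mathcal O$-points. Also $N(k)=RN(k)$. The claim follows.

(b) The first map is bijective by (a). Let $U,U^-$ be the unipotent radicals of $P$ and its opposite. The group $H(k)$ is generated by $L(k)$, $U(k)$ and $U^-(k)$, so $L(k)/R\to H(k)/R$ is surjective.

Suppose $h\in H(\mathcal O)$ satisfies $h(0)=1$ and $h(1)\in L(k)$. Both closed points of $\operatorname{Spec}\mathcal O$ map into the open cell $U^-\times L\times U$. Hence $h$ factors through that cell, and projecting to $L$ gives $h(1)\in RL(k)$. ∎

We use two published theorems.

**(G)** [Gi09, Théorème 7.2]. If $G$ is simply connected, absolutely almost simple and isotropic, then $G(k)^+=RG(k)$.

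**(NP)** [Gi97a, Théorème II.3.2], [Me96b, Theorem 3.9]. Let $\operatorname{char}k=0$, let $L$ be reductive, and let $\omega:L\to\mathbb G_m$ be a surjective homomorphism with connected kernel. For every finite extension $E/k$,
$$N_{E/k}\bigl(\omega(RL(E))\bigr)\subset\omega(RL(k)).$$

## 3. Specialization to a parahoric quotient

Let $F$ be complete for a discrete valuation, with valuation ring $\mathfrak o$, uniformizer $\varpi$ and infinite residue field $k$. Let $G$ be a simply connected, absolutely almost simple $F$-group that splits over an unramified extension.

We use the following facts from Bruhat–Tits theory [BT, §§4.6, 5.1, 5.2]; see also [Pr20]. They do not require $k$ to be perfect.

* **(B1)** The building of $G$ over $F$ is the Galois-fixed part of the building over the maximal unramified extension. It is a contractible simplicial complex. A closed chamber is a strict fundamental domain for $G(F)$.
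* **(B2)** The stabilizer of a facet $f$ is $\mathcal G_f(\mathfrak o)$, where $\mathcal G_f$ is a smooth affine model of $G$. The special fibre $\overline{\mathcal G}_f$ is an extension of a reductive $k$-group $M_f$ by a split unipotent group. The $k$-rank of $M_f$ equals the $F$-rank of $G$.
* **(B3)** If $f$ is a face of $f'$, the identity of $G$ extends to $\mathcal G_{f'}\to\mathcal G_f$. The image $Q$ of $\overline{\mathcal G}_{f'}$ in $M_f$ is a parabolic $k$-subgroup, and the induced map $M_{f'}\to Q/R_u(Q)$ is an isomorphism.

**Theorem 3.1.** *Suppose $G$ is isotropic. For every facet $f$, the reduction map $\mathcal G_f(\mathfrak o)\to M_f(k)/R$ extends to a homomorphism on $G(F)$, which induces a surjection*
$$W(F,G)\twoheadrightarrow M_f(k)/R.$$

*Proof.* Let $f,f',Q$ be as in (B3), and consider
$$\overline{\mathcal G}_{f'}(k)/R\to Q(k)/R\to M_{f'}(k)/R.$$
The composite and the second arrow are bijective by Lemma 2.1(a), so the first arrow is bijective. The map $Q(k)/R\to M_f(k)/R$ is bijective by Lemma 2.1(b). Hence
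$$\overline{\mathcal G}_{f'}(k)/R\longrightarrow\overline{\mathcal G}_f(k)/R\cong M_f(k)/R$$
is an isomorphism. These isomorphisms are transitive along chains of faces, because the morphisms of models all extend the identity of $G$.

Fix a chamber $C$ having the given facet as a face. Use the above isomorphisms to identify $\overline{\mathcal G}_f(k)/R$ with $V=\overline{\mathcal G}_C(k)/R$ for every face $f$ of $C$. We obtain homomorphisms $\mathcal G_f(\mathfrak o)\to V$ compatible with all inclusions among these stabilizers.

A group acting on a simply connected complex with a strict fundamental domain is the direct limit of the stabilizers of the faces of that domain [BH, II.12.21]. In rank one, the only case we use, this is the amalgam decomposition of a group acting on a tree. So the homomorphisms extend to $\rho:G(F)\to V$. By smoothness and Hensel's lemma, $\rho$ is surjective.

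The kernel of $\rho$ is normal. It is also open, since it contains the kernel of $\mathcal G_C(\mathfrak o)\to\overline{\mathcal G}_C(k)$. Let $U$ be the unipotent radical of a parabolic $F$-subgroup. There is a cocharacter $\lambda$ over $F$ such that
$$\lambda(\varpi)^n\,g\,\lambda(\varpi)^{-n}\to1\qquad\text{for all }g\in U(F).$$
Thus $U(F)\subset\ker\rho$, and $\rho$ kills $G(F)^+$. ∎

We next prescribe the quotient $M_f$. Let $G_0$ be a split, simply connected, almost simple $k$-group, with split maximal torus $T$ and root system $\Phi$. For $x\in X_*(T)\otimes\mathbb Q$, let $M_0\supset T$ be the reductive subgroup of $G_0$ with root system
$$\Phi_x=\{\alpha\in\Phi:\alpha(x)\in\mathbb Z\}.$$

**Proposition 3.2.** *Let $M$ be the inner twist of $M_0$ by a Galois cocycle $z$ with values in $M_0(k_s)$, and suppose $M$ has $k$-rank $r\geq1$. Then there is a form $G$ of $G_0$ over $F=k((t))$ such that $G$ has $F$-rank $r$, $G$ contains $M_F$, and $W(F,G)$ surjects onto $M(k)/R$.*

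*Proof.* Regard $x$ as a point of the standard apartment of $G_{0,F}$. Let $\tilde{\mathfrak o}$ be the valuation ring of the maximal unramified extension. The parahoric group $\mathcal G_x(\tilde{\mathfrak o})$ is generated by $T(\tilde{\mathfrak o})$ and the groups $u_\alpha(t^n\tilde{\mathfrak o})$ with $n\ge-\alpha(x)$. Its reductive quotient has maximal torus $T$ and root system $\Phi_x$ [BT, §4.6].

The point $x$ defines a cocharacter of the adjoint group of $M_0$. Conjugation by $x(t)^{-1}$ gives an embedding $j:M_{0,F}\to G_{0,F}$ with
$$j|_T=\mathrm{id},\qquad j(u_\alpha(c))=u_\alpha(t^{-\alpha(x)}c)\quad(\alpha\in\Phi_x).$$
It maps $M_0(\tilde{\mathfrak o})$ into $\mathcal G_x(\tilde{\mathfrak o})$, so it extends to $M_{0,\mathfrak o}\to\mathcal G_x$ [BT, 1.7]. The induced map from $M_0$ to the reductive quotient is an isomorphism on $T$ and on each root group. Hence it is an isomorphism.

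Let $G$ be the inner twist of $G_{0,F}$ by the unramified cocycle $j(z)$. It contains $M_F$. The values of $j(z)$ fix $x$, so $x$ is fixed by the twisted Galois action and lies in the building of $G$. The associated model is the twist of $\mathcal G_x$, and its reductive quotient is $M$. Now apply (B2) and Theorem 3.1. ∎

## 4. Proof of Theorem A

### 4.1. Reductions

We may assume $\operatorname{char}k=0$, as in [Gi09, §7]. Indeed, the groups in question are not quasi-split, so $k$ is infinite. In positive characteristic, lift $G$ to a semisimple group scheme over a Cohen ring of $k$. The schemes of parabolic subgroups are smooth and projective, so the generic fibre has the same Tits index. Its Whitehead group surjects onto $G(k)/R=W(k,G)$ by Theorem 3.1 and (G).

In each case below, a single simple root $\alpha$ is circled. Let $L$ be the corresponding Levi subgroup, $L'$ its simply connected derived group, and $S\cong\mathbb G_m$ its connected centre. The fundamental weight attached to $\alpha$ gives an exact sequence
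$$1\to L'\to L\xrightarrow{\ \omega\ }\mathbb G_m\to1.$$
Let $\mathfrak g_i\subset\operatorname{Lie}G$ be the sum of the root spaces with $\alpha$-coefficient $i$. It is a representation of $L$ defined over $k$.

By (G) and Lemma 2.1, we must show that $L(k)=RL(k)$. For an extension $E/k$ put $\Omega(E)=\omega(RL(E))$. If $L_E$ is quasi-split, then $\alpha^\vee$ gives a section of $\omega$ over $E$, so $\Omega(E)=E^\times$. Thus (NP) gives
$$N_{E/k}(E^\times)\subset\Omega(k)\quad\text{if $E/k$ is finite and $L_E$ is quasi-split.}\tag{1}$$

**Lemma 4.1.** *Suppose that $L'(k)/R=1$, that $k^{\times2}\subset\Omega(k)$, and that $\omega(L(k'))=\Omega(k')$ for some extension $k'/k$ of odd degree. Then $L(k)/R=1$.*

*Proof.* Let $\lambda\in\omega(L(k))$. By (NP), $\lambda^{[k':k]}\in\Omega(k)$. Since $\lambda^2\in\Omega(k)$, we get $\lambda\in\Omega(k)$. Hence $L(k)=RL(k)\cdot L'(k)=RL(k)$. ∎

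### 4.2. Multipliers

For a quadratic form $q$, let $G(q)$ be the group of multipliers of its similitudes. Let $\mathrm{Hyp}(q)$ be the group generated by $k^{\times2}$ and the norms from finite extensions over which $q$ is hyperbolic. We use two facts from [PTW, §2].

* **(Q1)** If $\dim q=12$ and $q$ has trivial discriminant and Clifford invariant, then $G(q)=\mathrm{Hyp}(q)$.
* **(Q2)** In any characteristic, if $E_1,E_2$ are extensions of $k$ of degree at most 2, an element that is a norm from both lies in $k^{\times2}N_{E_1E_2/k}((E_1E_2)^\times)$.

The next lemma follows the method of [PTW]; compare [AB, §3].

**Lemma 4.2.** *Let $q$ be anisotropic of dimension 10, with trivial discriminant and with Clifford invariant the class of a quaternion algebra $Q$. Then $G(q)\subset\mathrm{Hyp}(q)$.*

*Proof.* Let $\lambda\in G(q)$ be a non-square. We use the following observation twice.

$(*)$ If $\varphi\ne0$ is anisotropic and $\lambda\in G(\varphi)$, then $\lambda$ is a norm from a quadratic extension over which $\varphi$ is isotropic.

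To see this, take a similitude $g$ with multiplier $\lambda$ and a vector $v\neq0$. Then $v$ and $gv$ span a plane. On it, $\varphi$ is similar to the norm form of a quadratic extension, and $\lambda=\varphi(gv)/\varphi(v)$ is a norm from that extension.

By Pfister's theorem, 10-dimensional forms in $I^3$ are isotropic. So $Q$ is a division algebra. Let $n_Q$ be its norm form. Since $q\equiv n_Q \bmod I^3k$, the 8-dimensional form $\langle1,-\lambda\rangle n_Q$ lies in $I^4k$. It is hyperbolic by the Arason–Pfister theorem. By $(*)$, $\lambda$ is a norm from a quadratic extension $E_1=k(\sqrt d)$ that splits $Q$.

The form $q_{E_1}$ lies in $I^3$, so it is isotropic. Hence
$$q\cong b\langle1,-d\rangle\perp q',\qquad\dim q'=8.$$
Witt cancellation gives $\lambda\in G(q')$. By $(*)$, $\lambda$ is a norm from a quadratic extension $E_2$ over which $q'$ is isotropic.

Over $E_1E_2$, the form $q'$ is isotropic, 8-dimensional and in $I^3$. It is therefore hyperbolic, and so is $q$. Apply (Q2). ∎

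### 4.3. The index $E_{7,1}^{48}$

Here $\alpha=\alpha_6$ and $L'$ has inner type $D_5\times A_1$. The module $\mathfrak g_2$ is the vector representation of $D_5$. The module $\mathfrak g_1$ is a half-spin representation tensored with the standard representation of $A_1$. Hence
$$L'=\mathrm{Spin}(q)\times\mathrm{SL}_1(Q),$$
where $q$ is an anisotropic 10-dimensional form on $\mathfrak g_2$ with trivial discriminant. Since $\mathfrak g_1$ is defined over $k$, its Tits algebra is split. Thus the Clifford invariant of $q$ is $[Q]$.

The torus $S$ is the image of
$$s=2\alpha_1^\vee+3\alpha_2^\vee+4\alpha_3^\vee+6\alpha_4^\vee+5\alpha_5^\vee+4\alpha_6^\vee+2\alpha_7^\vee .$$
The group $L$ acts on $\mathfrak g_2$ by proper similitudes. The element $s(t)$ acts as the scalar $t^2$, and $\omega(s(t))=t^4$. So the multiplier character is $\omega$. Let $\pi:L\to\mathrm{PGO}^+(q)$ be the induced map.

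The kernel of $\pi$ is $S\cdot Z(G)\cdot\mathrm{SL}_1(Q)$. The centre $Z(G)$ is generated by
$$\alpha_2^\vee(-1)\alpha_5^\vee(-1)\alpha_7^\vee(-1)=s(-1)\alpha_7^\vee(-1).$$
Also $S\cap\mathrm{SL}_1(Q)=1$, because the first two coefficients of $s$ are coprime. Hence $\ker\pi=S\times\mathrm{SL}_1(Q)$. This group is rational, so its $k$-points lie in $RL(k)$.

Put $L_1=S\cdot\mathrm{Spin}(q)$. The last two coefficients of $s$ show that $S\cap\mathrm{Spin}(q)=s(\mu_2)$. This group acts trivially on $\mathfrak g_2$, so $L_1/S=\mathrm{SO}(q)$. The latter is rational by the Cayley transform. Hence $L_1(k)\subset RL(k)$ by Lemma 2.1(a), and $L_1(k)\to\mathrm{SO}(q)(k)$ is onto.

Now let $l\in L(k)$. If $q_E$ is hyperbolic, then $Q_E$ is split and so is $L_E$. By Lemma 4.2 and (1),
$$\omega(l)\in k^{\times2}\,\Omega(k).$$
After multiplying $l$ by an element of $RL(k)$, we may assume $\omega(l)=c^2$ with $c\in k^\times$. Then $c^{-1}l|_{\mathfrak g_2}\in\mathrm{SO}(q)(k)$. Therefore
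$$l\in L_1(k)\cdot(\ker\pi)(k)\subset RL(k).$$

### 4.4. The index ${}^2E_{6,1}^{35}$

Here $\alpha=\alpha_2$ and $L'=\mathrm{SU}(B,\tau)$, where $B$ has degree 6 over a quadratic extension $K=k(\sqrt\delta)$.

The torus $S$ is the image of the highest coroot, on which $\omega$ is $t\mapsto t^2$. So $k^{\times2}\subset\Omega(k)$, and likewise over every extension of $k$. Moreover $L=(\mathbb G_m\times L')/\mu_2$. The map $(t,g)\mapsto tg$ embeds $L$ in the group of similitudes of $(B,\tau)$, and $\omega$ becomes the multiplier.

The $k$-module $\mathfrak g_1$ is a form of the third exterior power of the standard representation. Its Tits algebra is the discriminant algebra $D(B,\tau)$, which becomes Brauer equivalent to $B^{\otimes3}$ over $K$ [KMRT, §§10.E, 27.B]. Both algebras are therefore split. In particular $B$ has index 1 or 3.

Chernousov and Merkurjev [CM] proved that $\mathrm{SU}(B,\tau)(k)/R$ is the reduced unitary Whitehead group of $B$. This group is trivial for square-free index by Yanchevskii's theorem; see [KMRT, §17]. So $L'(k)/R=1$.

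There is an extension $k'/k$ of degree 1 or 3 such that $Kk'$ splits $B$. Indeed, if $B=M_2(D)$ with $D$ a division algebra, then $D$ has a unitary $K/k$-involution. A symmetric element outside $k$ generates a suitable cubic field.

Over $k'$, the involution $\tau$ is adjoint to a hermitian form $h=\langle a_1,\dots,a_6\rangle$. Its trace form is
$$q=\langle1,-\delta\rangle\otimes\langle a_1,\dots,a_6\rangle.$$
This has trivial discriminant. Its Clifford invariant $(\delta,-a_1\cdots a_6)$ is the class of $D(B,\tau)_{k'}$ [KMRT, (10.35)], so it is trivial. By (Q1),
$$\omega(L(k'))\subset G(q)=\mathrm{Hyp}(q).$$
If $q_E$ is hyperbolic, then either $\delta\in E^{\times2}$ and $L'_E\cong\mathrm{SL}_6$, or $h_E$ is hyperbolic. In both cases $L_E$ is quasi-split. So (1), applied over $k'$, gives $\mathrm{Hyp}(q)\subset\Omega(k')$. Lemma 4.1 now applies. This completes the proof of Theorem A. ∎

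### 4.5. The trialitarian indices

For ${}^{3,6}D_{4,1}^9$ there are a cubic extension $E/k$ and a quaternion $E$-algebra $Q$ with trivial corestriction such that
$$L=\{x\in R_{E/k}\mathrm{GL}_1(Q):\operatorname{Nrd}x\in\mathbb G_m\},\qquad\omega=\operatorname{Nrd}.$$
The first two hypotheses of Lemma 4.1 are clear.

Take $k'=E$. Then $E\otimes k'=k'\times K$ with $K$ quadratic étale, and $Q\otimes k'=Q_1\times Q_2$ with $[Q_1]=\operatorname{cor}_{K/k'}[Q_2]$. The group $L_{k'}$ is an $\mathrm{SL}_1(Q_1)$-torsor over
$$H=\{x\in R_{K/k'}\mathrm{GL}_1(Q_2):\operatorname{Nrd}x\in\mathbb G_m\}.$$
The variety $H$ is open in a nondegenerate isotropic quadric cone, so it is rational.

Let $\lambda$ be the reduced norm of the generic point of $H$. Then
$$(\lambda)\cup[Q_1]=\operatorname{cor}\bigl((\lambda)\cup[Q_2]\bigr)=0.$$
So $\lambda$ is a reduced norm of $Q_1$, by the Merkurjev–Suslin theorem. The torsor is thus generically trivial, and $L_{k'}$ is rational. Lemma 4.1 gives $W(k,G)=1$.

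## 5. Two facts about triquadratic extensions

Let $\ell/k$ be Galois with group $\Gamma\cong(\mathbb Z/2)^3$ and basis $\gamma_1,\gamma_2,\gamma_3$. Let $k_i$ be the quadratic subfield fixed by $\Gamma_i=\langle\gamma_j:j\ne i\rangle$. Let $\Pi\subset\ell^\times$ be the subgroup generated by the groups $(\ell^g)^\times$ for $1\neq g\in\Gamma$.

**Proposition 5.1.** *Let $k_0$ be an algebraically closed field. For each of the following properties, there is such an extension $\ell/k$, with $k\supset k_0$, that has the property.*

(a) *Some $c\in\ell^\times\setminus\Pi$ satisfies $N_{\ell/k}(c)\in k^{\times2}$.*

(b) *Some $\lambda\in k^\times\setminus k^{\times2}N_{\ell/k}(\ell^\times)$ is a norm from each of $k_1,k_2,k_3$.*

In characteristic not 2, examples of (b) are due to Tignol and Sivatski; see [AB, §5]. We prove both parts in all characteristics by a standard argument on tori (compare [CTS]).

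**Lemma 5.2.** *Let $P\to T$ be a homomorphism of $k$-tori split by $\ell$. Suppose that $X_*(P)$ is a permutation lattice and that $X_*(P)\to X_*(T)$ is surjective, with kernel $C$. If $P\to T$ has a rational section, then $C\otimes\mathbb Z_2$ is a direct sum of modules $\mathbb Z_2[\Gamma/\Delta]$.*

*Proof.* We have an exact sequence of character lattices
$$0\to\hat T\to\hat P\to C^\vee\to0.$$
Let the section be defined on $U\subset T$, and put $N=\ell[U]^\times/\ell^\times$. Since $\ell[T]$ is a Laurent polynomial ring, there is an exact sequence
$$0\to\hat T\to N\to D\to0,$$
where $D$ is the permutation lattice on the prime divisors of $T_\ell$ outside $U_\ell$.

Pullback by the section gives a map $\hat P\to N$ that is the identity on $\hat T$. Comparing the two sequences, we obtain an exact sequence
$$0\to\hat P\to N\oplus C^\vee\to D\to0.$$
It splits, because $\operatorname{Ext}^1_\Gamma$ vanishes between permutation lattices. So $C^\vee$, and hence $C$, is a direct summand of a permutation lattice.

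The ring $\mathbb Z_2[\Gamma]$ is local, so its cyclic modules $\mathbb Z_2[\Gamma/\Delta]$ are indecomposable. The Krull–Schmidt theorem finishes the proof. ∎

*Proof of Proposition 5.1.* Start with any $(\mathbb Z/2)^3$-extension $\ell/k$ of $k=k_0(z)$. One exists by Kummer or Artin–Schreier theory. In each part we choose a torus $T$ and show that $\ell(T)/k(T)$ has the required property. Write $\varepsilon$ for augmentation, and put $\nu_\Gamma=\sum_{g\in\Gamma}g$.

(a) Let
$$T=\{(c,y)\in R_{\ell/k}\mathbb G_m\times\mathbb G_m:N_{\ell/k}(c)=y^2\},\qquad P=\prod_{g\ne1}R_{\ell^g/k}\mathbb G_m.$$
Map $(c_g)$ to $\bigl(\prod c_g,\ \prod N_{\ell^g/k}(c_g)\bigr)$. On cocharacters this is the sum map
$$\bigoplus_{g\neq1}(1+g)\mathbb Z[\Gamma]\longrightarrow\{n\in\mathbb Z[\Gamma]:\varepsilon(n)\text{ is even}\}.$$
It is surjective. Indeed, the target is the ideal generated by $2$ and the elements $1+g$, and for distinct nontrivial $g,h$ we have
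$$2=(1+g)+(1+h)-g(1+gh).$$
The kernel $C$ has rank $28-8=20$, and $C^\Gamma$ has rank $7-1=6$.

Let $(c,y)$ be the generic point of $T$, and suppose $c\in\Pi$ over $k(T)$. Then $(c,y)$ or $(c,-y)$ lifts to $P(k(T))$. After composing with the translation by $(1,-1)$ if necessary, we get a rational section. By Lemma 5.2, $C\otimes\mathbb Z_2$ is a sum of modules $\mathbb Z_2[\Gamma/\Delta]$. There are exactly six summands, since $C^\Gamma$ has rank 6.

No summand has $\Delta=1$. Indeed, $\nu_\Gamma$ kills $X_*(P)/2$, hence also its submodule $C/2$, but it does not kill $\mathbb F_2[\Gamma]$.

The construction of $C$ is invariant under $\operatorname{Aut}\Gamma$. So, by Krull–Schmidt, the multiplicity of $\mathbb Z_2[\Gamma/\Delta]$ depends only on $|\Delta|$. There are seven subgroups of order 2 and seven of order 4, so none of these occurs. Thus $\Gamma$ acts trivially on $C$, which contradicts $20\ne6$.

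(b) Let $T\subset\prod_iR_{k_i/k}\mathbb G_m$ be the torus of triples $(x_1,x_2,x_3)$ with equal norms. Let
$$P=R_{\ell/k}\mathbb G_m\times\mathbb G_m\times\prod_iR_{k_i/k}\mathbb G_m,$$
and map $(c,r,(b_i))$ to $\bigl(r\,N_{\ell/k_i}(c)\,b_i/\gamma_i(b_i)\bigr)_i$.

The lattice $X_*(T)$ consists of the triples in $\bigoplus_i\mathbb Z[\Gamma/\Gamma_i]$ with equal augmentations. The map on cocharacters is
$$(n,m,(b_i))\longmapsto\bigl(n+m(1+\gamma_i)+(1-\gamma_i)b_i\bigr)_i .$$
It is surjective: $n=1$ gives augmentation 1, and the $b_i$ give all triples of augmentation 0. Its kernel satisfies
$$C\otimes\mathbb Q\cong\mathbb Q[\Gamma]\oplus\mathbb Q^3.$$

Let $\lambda$ be the common norm of the generic point of $T$. If $\lambda=r^2N(c)$ over $k(T)$, then Hilbert's Theorem 90 lifts the generic point to $P$. By Lemma 5.2, $C\otimes\mathbb Z_2$ is then a sum of exactly four modules $\mathbb Z_2[\Gamma/\Delta]$.

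On $C$ we have $\varepsilon(n)+2m=0$. Hence $\nu_\Gamma C\subset2X_*(P)\cap C=2C$, and no summand is free. Each summand therefore contains 0, 1 or 3 nontrivial characters. Two summands with three nontrivial characters would share one, whereas each occurs only once in $C\otimes\mathbb Q$. So the four summands contain at most $3+1+1+1=6$ of the seven nontrivial characters. This is a contradiction. ∎

## 6. The indices $E_{7,1}^{66}$ and $E_{8,1}^{133}$

### 6.1. Groups attached to an algebra of degree 8

Let $A$ be a central simple algebra of degree 8 over an infinite field $K$, with $2[A]=0$. The obstruction to lifting its class from $H^1(K,\mathrm{PGL}_8)$ to $H^1(K,\mathrm{SL}_8/\mu_2)$ is
$$2[A]\in H^2_{\rm fppf}(K,\mu_4)\subset\operatorname{Br}K.$$
So there is a Galois cocycle $z$ in $\mathrm{SL}_8/\mu_2$ that gives $A$.

For $n=2,4$ put
$$H_n(A)=\{(a,y)\in\mathrm{GL}_1(A)\times\mathbb G_m:\operatorname{Nrd}a=y^n\}.$$
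Its quotient by the split torus $\{(c,c^{8/n})\}$ is $\mathrm{SL}_1(A)/\mu_{8/n}$. By Lemma 2.1(a),
$$(\mathrm{SL}_1(A)/\mu_{8/n})(K)/R\cong H_n(A)(K)/R.\tag{2}$$

**Proposition 6.1.** *Let $F=K((t))$.*

(a) *For every biquaternion division $K$-algebra $D$, there is a simply connected $F$-group $G$ of index $E_{7,1}^{66}$ such that $W(F,G)$ surjects onto $SK_1(D)$.*

(b) *If $A$ is a division algebra, there is an $F$-group $G$ of index $E_{8,1}^{133}$ such that $W(F,G)$ surjects onto $H_2(A)(K)/R$.*

*Proof.* (a) Realize $E_7$ in the sum-zero hyperplane of $\mathbb Q^8$. Its roots are the vectors $e_i-e_j$ and the vectors $\frac12(\pm1,\dots,\pm1)$ with four plus signs. We identify roots with coroots.

For $x=e_1-\frac18\sum e_i$, the system $\Phi_x=\{e_i-e_j\}$ has type $A_7$. Its lattice has index 2 in the $E_7$ lattice, so $M_0=\mathrm{SL}_8/\mu_2$.

Take $A=M_2(D)$ and twist by $z$. The group $M=\mathrm{SL}_2(D)/\mu_2$ has rank one. Its maximal split torus is the image of the coroot $\frac12(1,1,1,1,-1,-1,-1,-1)$.

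Proposition 3.2 gives a group $G$ of rank one with this maximal split torus. The roots of $E_7$ orthogonal to a given root form a system of type $D_6$. So $G$ has index $E_{7,1}^{66}$. By (2), $W(F,G)$ surjects onto $H_4(A)(K)/R$.

The section $y\mapsto(\operatorname{diag}(y,1),y)$ shows that $H_4(A)=\mathrm{SL}_2(D)\rtimes\mathbb G_m$. As a variety this is a product, so
$$H_4(A)(K)/R\cong\mathrm{SL}_2(D)(K)/R.$$
By (G) and the Dieudonné determinant, the right side is $SK_1(D)$.

(b) In $E_8$, the coefficient of $\alpha_3$ in the highest root $\theta$ is 4. Let $x$ be one quarter of the third fundamental coweight. Then $\Phi_x$ has type $A_7\times A_1$. A basis consists of the chain $\alpha_2,\alpha_4,\alpha_5,\dots,\alpha_8,-\theta$ together with $\alpha_1$.

The quotient of the coroot lattice of $E_8$ by that of $\Phi_x$ is cyclic of order 4, generated by $\alpha_3^\vee$. The node $\alpha_3$ is joined exactly to $\alpha_1$ and to the second node of the chain. Therefore
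$$M_0=(\mathrm{SL}_8\times\mathrm{SL}_2)/\mu_4,\qquad\mu_4=\{(\zeta,\zeta^2)\}.$$
The image of $\mathrm{SL}_8$ in $M_0$ is $\mathrm{SL}_8/\mu_2$. Twisting by $z$ gives
$$M=(\mathrm{SL}_1(A)\times\mathrm{SL}_2)/\mu_4.$$
This group has rank one, with maximal split torus $\alpha_1^\vee(\mathbb G_m)$. The roots of $E_8$ orthogonal to $\alpha_1$ form a system of type $E_7$. So the group $G$ of Proposition 3.2 has index $E_{8,1}^{133}$.

A minimal parabolic subgroup of $M$ has Levi subgroup $(\mathrm{SL}_1(A)\times\mathbb G_m)/\mu_4$. The quotient of the latter by $\mathbb G_m$ is $\mathrm{SL}_1(A)/\mu_4$. Lemma 2.1 and (2) give $M(K)/R\cong H_2(A)(K)/R$. ∎

### 6.2. Twisted Laurent series, and the case $E_{7,1}^{66}$

Let $\ell/k$ be Galois with group $\Gamma\cong(\mathbb Z/2)^r$ and basis $\gamma_1,\dots,\gamma_r$. Let $A_r$ be the division ring of iterated Laurent series over $\ell$ in commuting variables $j_1,\dots,j_r$, subject to
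$$j_ic=\gamma_i(c)j_i\qquad(c\in\ell).$$
Its centre is $K=k((t_1))\cdots((t_r))$, where $t_i=j_i^2$. It is the tensor product of the $r$ quaternion algebras $(k_iK/K,t_i)$, with $k_i$ defined as in Section 5. For $c\in\ell$ we have $\operatorname{Nrd}c=N_{\ell/k}(c)$.

If $a\ne0$ has leading term $cj^n$, with $n\in\mathbb Z^r$, put $\operatorname{lc}(a)=c$. Then
$$\operatorname{lc}(ab)=\operatorname{lc}(a)\,\gamma^n(\operatorname{lc}b),\qquad\gamma^n=\textstyle\prod_i\gamma_i^{n_i}.\tag{3}$$

We recall Platonov's example. Take $r=2$, and let $k$ be any nonarchimedean local field. Let $I_\Gamma\ell^\times$ be the group generated by the elements $g(b)/b$. By (3), $\operatorname{lc}$ induces a homomorphism $A_2^\times\to\ell^\times/I_\Gamma\ell^\times$, which kills commutators. Local class field theory gives
$$\ker N_{\ell/k}/I_\Gamma\ell^\times=\hat H^{-1}(\Gamma,\ell^\times)\cong\hat H^{-3}(\Gamma,\mathbb Z)=\mathbb Z/2.$$
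So some $c\in\ell^\times$ of reduced norm 1 is not a product of commutators. Thus $SK_1(A_2)\ne1$, and Proposition 6.1(a) proves Theorem B for $E_{7,1}^{66}$.

*Remark.* This group is a twist by a cocycle in the simply connected split group, so its Tits algebras are trivial. Its anisotropic kernel is therefore the spin group of a 12-dimensional form in $I^3$, exactly as for $E_{8,2}^{66}$. In characteristic 0, its *adjoint* group is $R$-trivial by [PTW, end of §4].

### 6.3. The case $E_{8,1}^{133}$

**Lemma 6.2.** *Let $A$ be a division $K$-algebra of degree 8 with a symplectic involution $\sigma$. Put $J=\{b+\sigma(b):b\in A\}$, and let $\Sigma\subset A^\times$ be the subgroup generated by $J\setminus\{0\}$. If $(a,y)\in RH_2(A)(K)$, then $a\in\Sigma$.*

*Proof.* Consider the algebraic subgroup $V\subset\mathrm{GL}_2(A)$ generated by the matrices
$$\begin{pmatrix}a&0\\0&\sigma(a)^{-1}\end{pmatrix},\qquad\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\s&1\end{pmatrix}\qquad(a\in\mathrm{GL}_1(A),\ s\in J).$$
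Over a splitting field, $\sigma(a)=wa^{\mathsf T}w^{-1}$ with $w$ alternating. Then $J=\mathrm{Alt}\cdot w^{-1}=w\cdot\mathrm{Alt}$, where $\mathrm{Alt}$ is the space of alternating matrices. So $V$ becomes the conjugate of the standard split $\mathrm{SO}_{16}$ by $\operatorname{diag}(1,w)$. The three families are a Levi subgroup and the unipotent radicals of two opposite parabolic subgroups.

Let $\tilde V$ be the simply connected cover of $V$. Its corresponding Levi subgroup is obtained by adjoining the half-spin weight, which is a square root of $\operatorname{Nrd}$. So that Levi subgroup is $H_2(A)$.

By (G), $(a,y)\in\tilde V(K)^+$. This group is generated by the $K$-points of the two opposite unipotent radicals [BoT, 6.2]. Hence $\operatorname{diag}(a,\sigma(a)^{-1})$ is a product of the displayed unipotent matrices.

Consider the set of column vectors
$$X=\{(c,0):c\in\Sigma\}\cup\{(sc,c):c\in\Sigma,\ s\in J\}.$$
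It is stable under the upper unipotent matrices. The set $J\setminus\{0\}$ is closed under inversion, because $s^{-1}Js^{-1}=J$. For $s\neq 0$ we have $(c,sc)=(s^{-1}(sc),sc)$. So $X$ is stable under interchange of the two coordinates, and hence also under the lower unipotent matrices.

Applying $\operatorname{diag}(a,\sigma(a)^{-1})$ to $(1,0)$ gives $(a,0)\in X$. Thus $a\in\Sigma$. ∎

Take $\ell/k$ and $c$ as in Proposition 5.1(a), with $N_{\ell/k}(c)=y^2$. Let $A=A_3$. The tensor product $\sigma$ of the three canonical quaternion involutions is symplectic [KMRT, (2.23)]. It acts termwise by
$$\sigma(bj^n)=(-1)^{n_1+n_2+n_3}\,g_n(b)\,j^n,\qquad g_n=\gamma^{n+(1,1,1)}.$$

We claim that $\operatorname{lc}(s)\in\Pi$ for every nonzero $s\in J$. Let $dj^n$ be the leading term of $s$. Then, for some $b\in\ell$,
$$d=b+(-1)^{n_1+n_2+n_3}g_n(b).$$
If $g_n=1$, then all $n_i$ are odd and $d=0$, which is impossible. So $g_n\ne1$ and $g_n(d)=\pm d$.

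If $g_n(d)=d$, then $d\in\Pi$. Otherwise the characteristic is not 2, and some $k_i$ contains an element $e\neq0$ with $g_n(e)=-e$. Then $e\in\Pi$, and $d/e$ is fixed by $g_n$. So again $d\in\Pi$, which proves the claim.

The group $\Pi$ is $\Gamma$-stable, and every element of $\Sigma$ is a product of nonzero elements of $J$. So (3) gives $\operatorname{lc}(\Sigma)\subset\Pi$. Hence $c\notin\Sigma$.

By Lemma 6.2, $(c,y)$ is nontrivial in $H_2(A)(K)/R$. Proposition 6.1(b) now proves Theorem B for $E_{8,1}^{133}$.

## 7. The index $E_{8,1}^{91}$

Take $\ell/k$ and $\lambda$ as in Proposition 5.1(b), and put
$$\mathcal N=k^{\times2}N_{\ell/k}(\ell^\times).$$
Since $k$ contains an algebraically closed field, every root of unity in $k$ is a square. Let $K=k((t_1))((t_2))((t_3))$. It has a henselian valuation $v:K^\times\to\mathbb Z^3$ and a leading coefficient homomorphism $\operatorname{lc}:K^\times\to k^\times$.

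Identify $\chi\in\operatorname{Hom}(\Gamma,\mathbb Z/2)$ with $(\chi(\gamma_i))_i\in\{0,1\}^3$. For $\chi\ne0$, let $k_\chi$ be the corresponding quadratic subfield and $n_\chi$ its norm form. Define the 14-dimensional form
$$q=\mathop{\perp}_{\chi\ne0}\ t^\chi n_\chi,\qquad t^\chi=t_1^{\chi_1}t_2^{\chi_2}t_3^{\chi_3}.$$

This form has trivial discriminant and Clifford invariant, because its Witt class is a sum of scaled 3-fold Pfister forms:

* In characteristic not 2, write $k_i=k(\sqrt{a_i})$. Then $q$ is Witt equivalent to $\bigotimes_i\langle1,t_i\rangle\perp\bigotimes_i\langle1,a_it_i\rangle$.
* In characteristic 2, the Witt class of $n_\chi$ is additive in $\chi$. So $q$ is Witt equivalent to $\sum_i t_i\bigl(\bigotimes_{j\ne i}\langle1,t_j\rangle\bigr)\otimes N_{k_i/k}$.

We use the following form of Springer's theorem, valid in every characteristic.

**(S)** Let $E$ be a henselian valued field. Let $\varphi_i$ be quadratic forms over its valuation ring with unimodular polar forms, and let $\pi_i\in E^\times$ have distinct values modulo $2v(E^\times)$. If the residue forms $\bar\varphi_i$ are all anisotropic, then $\perp\pi_i\varphi_i$ is anisotropic. If $\perp\pi_i\varphi_i$ is hyperbolic, then every $\bar\varphi_i$ is hyperbolic.

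For the first assertion, the nonzero values of each $\varphi_i$ have valuation in $2v(E^\times)$, so no cancellation is possible. For the second, use Hensel's lemma to split off hyperbolic planes until all residue forms are anisotropic, and apply the first assertion.

In particular, $q$ is anisotropic.

**Lemma 7.1.** *If $E/K$ is finite and $q_E$ is hyperbolic, then $\operatorname{lc}(N_{E/K}(E^\times))\subset\mathcal N$.*

*Proof.* Let $\Lambda$ be the value group of $E$, let $\kappa$ be its residue field, and put $e=[\Lambda:\mathbb Z^3]$. The degree formula for complete discretely valued fields, applied three times, gives $[E:K]=e[\kappa:k]$.

Put $\nu=\operatorname{lc}\circ N_{E/K}$. Since $K$ is henselian, the characteristic polynomial of a unit $a$ reduces to a power of the minimal polynomial of $\bar a$. Hence
$$\nu(a)=N_{\kappa/k}(\bar a)^e.\tag{4}$$

Choose a basis $m_1,m_2,m_3$ of $\mathbb Z^3$ and positive integers $e_i$ such that the $m_i/e_i$ form a basis of $\Lambda$. Then $e=e_1e_2e_3$. Choose $\pi_i\in E$ of value $m_i/e_i$, and write $t^{m_i}=u_i\pi_i^{e_i}$ with $u_i$ a unit.

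Since $\nu(t^{m_i})=1$, we have $\nu(\pi_i)^{e_i}=N_{\kappa/k}(\bar u_i)^{-e}$. Roots of unity are squares, so
$$\nu(\pi_i)\equiv N_{\kappa/k}(\bar u_i)^{e/e_i}\pmod{k^{\times2}}.\tag{5}$$
The units and the $\pi_i$ generate $E^\times$. There are three cases.

*At least two $e_i$ are even.* Then all exponents in (4) and (5) are even, and we are done.

*All $e_i$ are odd.* Then the values of the $t^\chi$ are distinct modulo $2\Lambda$. By (S), every $n_\chi$ splits over $\kappa$. So $\ell$ embeds in $\kappa$, and $N_{\kappa/k}(\kappa^\times)\subset\mathcal N$.

*Exactly one $e_i$, say $e_1$, is even.* It suffices to show that $N_{\kappa/k}(\bar u_1)\in\mathcal N$. Put $\psi_i=m_i\bmod2$. Since $t^{\psi_1}\equiv u_1$ modulo $E^{\times2}$,
$$q_E\cong u_1n_{\psi_1}\ \perp\mathop{\perp}_{\chi\in\{\psi_2,\psi_3,\psi_2+\psi_3\}}t^\chi\,(n_\chi\perp u_1n_{\chi+\psi_1}).$$
The values of $1$ and of these three $t^\chi$ are distinct modulo $2\Lambda$. By (S), $n_{\psi_1}$ splits over $\kappa$. So $k_{\psi_1}\subset\kappa$, and $n_{\chi+\psi_1}\cong n_\chi$ over $\kappa$.

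By (S) again, $\langle1,\bar u_1\rangle n_\chi$ is hyperbolic over $\kappa$ for $\chi=\psi_2,\psi_3$. As $-1$ is a square, $\bar u_1$ is a norm from both $\kappa k_{\psi_2}$ and $\kappa k_{\psi_3}$. Their compositum is $\kappa\ell$. By (Q2),
$$\bar u_1\in\kappa^{\times2}N_{\kappa\ell/\kappa}((\kappa\ell)^\times).$$
Taking norms to $k$ gives $N_{\kappa/k}(\bar u_1)\in\mathcal N$. ∎

Let $\mathrm{GO}^+(q)$ be the identity component of the group of similitudes of $q$.

**Proposition 7.2.** $\mathrm{GO}^+(q)(K)/R\ne1$.

*Proof.* We first show that the multiplier of an $R$-trivial element has leading coefficient in $\mathcal N$. This is the easy half of Merkurjev's theorem [Me96a], whose argument works in any characteristic.

Let $g\in\mathrm{GO}^+(q)(\mathcal O)$ with $g(0)=1$, and let $f\in\mathcal O^\times\subset K(u)^\times$ be its multiplier. The form $q\perp-fq$ is hyperbolic over $K(u)$. Suppose a monic irreducible polynomial $p$ occurs in $f$ with odd exponent. Then (S), applied to the completion at $p$, shows that $q$ is hyperbolic over $K[u]/(p)$. Both $p(0)$ and $p(1)$ are nonzero norms from that field. Since
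$$f(1)=f(1)/f(0)=\prod_p\bigl(p(1)/p(0)\bigr)^{\operatorname{ord}_pf},$$
Lemma 7.1 gives $\operatorname{lc}(f(1))\in\mathcal N$.

On the other hand, the class of the cyclic algebra $(k_\chi/k,\lambda)$ is additive in $\chi$. So $\lambda$ is a norm from every $k_\chi$, say $\lambda=n_\chi(x_\chi)$. Multiplication by $x_\chi$ on each summand of $q$ is a similitude with multiplier $\lambda$. It lies in the torus of tuples with equal norms, hence in $\mathrm{GO}^+(q)(K)$. Since $\lambda\notin\mathcal N$, it is not $R$-trivial. ∎

The form $q$ has trivial discriminant and Clifford invariant, so it comes from a cocycle in the split group $\mathrm{Spin}_{14}$. This is the derived group of the Levi subgroup of split $E_8$ obtained by deleting $\alpha_1$.

Twist $E_8$ by this cocycle. We get a $K$-group $G$ with a parabolic subgroup whose Levi subgroup $L$ has the anisotropic derived group $\mathrm{Spin}(q)$. Thus $G$ has index $E_{8,1}^{91}$.

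Since $G$ is adjoint, the centre of $L$ is $\mathbb G_m$. Hence
$$L/\mathbb G_m\cong\mathrm{PGO}^+(q)\cong\mathrm{GO}^+(q)/\mathbb G_m.$$
By (G), Lemma 2.1 and Proposition 7.2,
$$W(K,G)\cong L(K)/R\cong\mathrm{GO}^+(q)(K)/R\neq1.$$
This completes the proof of Theorem B, and hence of Corollary C. ∎
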